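\documentclass[11pt,a4paper]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\G}{\mathbb G}
\newcommand{\E}{\mathbb E}
\newcommand{\pp}{\mathfrak p}
\newcommand{\sing}{\mathfrak S}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\newcommand{\ploc}{p_{\mathrm{loc}}}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\Avg}{Avg}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem*{approxformula}{The Approximation Formula}
\newtheorem*{weil}{The Weil bound}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}
\newtheorem{question}[prop]{Question}

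\title{The sharp range for discrete spherical averages over lacunary sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the discrete spherical maximal function over any lacunary sequence of radii is bounded on $\ell^p(\Z^d)$ for $p>\frac{d-1}{d-2}$. This holds for $d\ge5$, and for $d=4$ once the $2$-adic obstruction is excluded. For an explicit family of arbitrarily sparse sequences, even the weak-type bound fails at $p=\frac{d-1}{d-2}$. The range is therefore sharp, and a conjecture of Hughes predicting the exponent $\frac d{d-1}$ is false. More precisely, the critical exponent of each lacunary sequence equals that of a maximal function on the compact group $\widehat\Z^d$. From this we characterize the lacunary sequences that give boundedness for all $p>1$. The main tool is a sampling inequality of Ionescu--Wainger type for maximal functions.
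\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Spherical maximal functions in $\R^d$ and $\Z^d$}
Stein \cite{Stein} proved that the maximal average over all spheres in $\R^d$, $d\ge3$, is bounded on $L^p$ for $p>\frac d{d-1}$. Its arithmetic analogue is defined as follows. Let $d\ge4$. For $\lambda\in\N$ and a set $\Lambda\subset\N$ of squared radii, put
\[
A_\lambda f(x):=\frac{1}{\#\{y\in\Z^d:|y|^2=\lambda\}}\sum_{|y|^2=\lambda}f(x-y),
\qquad
M_\Lambda f:=\sup_{\lambda\in\Lambda}|A_\lambda f| .
\]
Magyar, Stein and Wainger \cite{MSW} showed that $M_\N$ is bounded on $\ell^p(\Z^d)$ for $d\ge5$ and $p>\frac d{d-2}$, and that this range is sharp. In $\Z^4$ the sphere $|y|^2=4^k$ has only $24$ points, so some restriction is needed there. We call $\Lambda$ \emph{admissible} if $d\ge5$, or if $d=4$ and the power of $2$ dividing $\lambda$ is bounded on $\Lambda$. The \emph{critical exponent} of $\Lambda$ is
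\[
p(\Lambda):=\inf\{p>1: M_\Lambda\text{ is bounded on }\ell^p(\Z^d)\}.
\]

\subsection{Lacunary radii}
A sequence $\Lambda=\{\lambda_k\}$ is \emph{lacunary} if $\inf_k\lambda_{k+1}/\lambda_k>1$. By a theorem of Calder\'on \cite{Calderon} and Coifman--Weiss \cite{CW}, the Euclidean spherical maximal function over a lacunary sequence of radii is bounded on $L^p(\R^d)$ for all $p>1$.

The discrete problem was first studied by Hughes \cite{H1}. Write
\[
n_\Lambda(q):=\#\{\lambda \bmod q:\lambda\in\Lambda\}.
\]
Hughes assumed that the primes split into good and bad ones. A good prime $\pp$ divides no $\lambda\in\Lambda$ and satisfies $n_\Lambda(\pp)\lesssim_\epsilon\pp^\epsilon$, while the bad primes satisfy $\sum\pp^{-s}<\infty$ for some $s\in(0,1]$. He obtained boundedness when $p\ge\frac d{d-1-s}$ and $p>\frac{d-1}{d-2}$.

For arbitrary lacunary sequences, Kesler, Lacey and Mena \cite{KLM} proved boundedness for $p>\frac{d-2}{d-3}$, $d\ge5$, and asked for the best exponent. Anderson and Madrid \cite{AM} gave the range $p>\frac{d+1}{d-1}$ for $d\ge4$, with $4\nmid\lambda$ when $d=4$. For certain highly composite sequences every $p>1$ is allowed \cite{Cook,KLM}. The behaviour of factorial sequences at $p=1$ was studied by Lee, Li, Liang and Shen \cite{LLLS}.

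\subsection{Congruence obstructions}
Zienkiewicz found arbitrarily sparse sequences for which $M_\Lambda$ is unbounded when $p<\frac d{d-1}$; see \cite{H1,CH}. Hughes \cite{H2} recently conjectured a formula for $p(\Lambda)$ when $d\ge5$. For lacunary $\Lambda$ it reads
\begin{equation}\label{eq:conj}
p(\Lambda)=1+\frac{\sup_\pp\delta_\pp(\Lambda)}{d-1}\le\frac d{d-1},
\end{equation}
where $\delta_\pp$ denotes $\pp$-adic upper Minkowski dimension.

This formula treats the primes one at a time. We shall see that a prime $\pp$ can increase the norm of $M_\Lambda$ by a factor $1+c\,\pp^{p'-d}$. One such factor is harmless when $p>\frac d{d-1}$. However, the Chinese Remainder Theorem allows the factors to multiply, and their product diverges as soon as $p'\ge d-1$.

\subsection{Results of this paper}
Our first theorem removes the hypotheses on the primes from the main theorem of \cite{H1} and answers the question of \cite{KLM}.

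\begin{thm}\label{thm:sharp}
Let $d\ge4$. If $\Lambda$ is admissible and lacunary, then $M_\Lambda$ is bounded on $\ell^p(\Z^d)$ for all $p>\frac{d-1}{d-2}$.

On the other hand, let $2\le m_1<m_2<\cdots$ be any integers and let $\Lambda=\{m_k!+2k+1:k\ge1\}$. Then $M_\Lambda$ is not of weak type $(p,p)$ for any $1\le p\le\frac{d-1}{d-2}$.
\end{thm}

In particular \eqref{eq:conj} is false. Sequences that occupy fewer residue classes do better. Define
\[
\delta(\Lambda):=\limsup_{\substack{q\to\infty\\ q\text{ a prime power}}}\frac{\log n_\Lambda(q)}{\log q}\in[0,1].
\]

\begin{thm}\label{thm:dimension}
If $d\ge4$ and $\Lambda$ is admissible and lacunary, then
\[
1+\frac{\delta(\Lambda)}{d-1}\le p(\Lambda)\le1+\frac{\delta(\Lambda)}{d-2}.
\]
For each value of $\delta(\Lambda)$ in $[0,1]$, each of the two bounds is attained by arbitrarily sparse sequences. In particular, $M_\Lambda$ is bounded on $\ell^p(\Z^d)$ for all $p>1$ if and only if $\delta(\Lambda)=0$.
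\end{thm}

The lower bound is of Zienkiewicz's type, and it is stated in \cite{H2} with $\sup_\pp\delta_\pp$ in place of $\delta$.

The upper bounds come from a local--global principle. Let $\G:=\widehat\Z^d=\prod_\pp\Z_\pp^d$, with its Haar probability measure. Let $\mu_\lambda$ be the weak limit, as $j\to\infty$, of the uniform probability measures on $\{x\in\G:|x|^2\equiv\lambda\bmod j!\}$. For locally constant $F$ on $\G$ put
\[
\cM_\Lambda F:=\sup_{\lambda\in\Lambda}|F*\mu_\lambda|,
\qquad
\ploc(\Lambda):=\inf\{p>1:\cM_\Lambda\text{ is bounded on }L^p(\G)\}.
\]

\begin{thm}\label{thm:localglobal}
If $d\ge4$ and $\Lambda$ is admissible and lacunary, then $p(\Lambda)=\ploc(\Lambda)$.
\end{thm}

For lacunary sequences, and up to the endpoint, this supplies the arithmetic characterization requested in \cite[Section 6]{H1}. We also find the optimal exponent in the setting of good and bad primes.

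\begin{cor}\label{cor:goodbad}
Let $d\ge4$, let $\Lambda$ be admissible and lacunary, and let $0\le s\le1$. Suppose that $n_\Lambda(\pp)\lesssim_\epsilon\pp^\epsilon$ outside a set of bad primes with $\sum\pp^{-s}<\infty$. Then $M_\Lambda$ is bounded on $\ell^p(\Z^d)$ for $p>\frac{d-s}{d-s-1}$. Under these hypotheses the exponent cannot be lowered.
\end{cor}

For example, let $\lambda_j=1+\prod_{i\le2^{j^w}}\pp_i$, where $w>1$ and $\pp_i$ is the $i$th prime. Then $n_\Lambda(\pp)\lesssim\log\pp$ for every $\pp$, so we may take $s=0$. The range $p\ge\frac d{d-2}$ found in \cite{H1} for these sequences becomes $p>\frac d{d-1}$.

\subsection{Notations}
\begin{itemize}
\item We write $e(t)=e^{2\pi it}$, $r=\sqrt\lambda$ and $p'=p/(p-1)$. The letter $\pp$ denotes a prime. Implicit constants may depend on $d$, $\Lambda$, $\epsilon$ and the exponents involved.
\item $\tau(q)$ and $\omega(q)$ count the divisors and the prime divisors of $q$. We often use $\tau(q)\lesssim q^\epsilon$ and $C^{\omega(q)}\lesssim_C q^\epsilon$.
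\item A tilde denotes the Fourier transform on $\R^d$, and a hat denotes it on $\Z^d$ or $\G$. The multiplier of a convolution operator $T$ is $\widehat T$. All our convolution kernels are even.
\item The characters of $\G$ are $e(\alpha\cdot x)$ with $\alpha\in(\Q/\Z)^d$, and $\den\alpha$ is the order of $\alpha$. We regard $\Z^d$ as a subgroup of $\G$, so periodic functions on $\Z^d$ are the same as locally constant functions on $\G$.
\item For a function or measure on $\G$, $\Delta_q$ is the projection to the frequencies with $\den\alpha=q$. We put $\Pi_N=\sum_{q\le N}\Delta_q$ and write $\cP_N$ for the range of $\Pi_N$. We also put $D_2=\Pi_2$ and $D_N=\Pi_N-\Pi_{N/2}$ for $N=4,8,\dots$.
\item $\sigma_r$ is the uniform probability measure on the sphere of radius $r$ in $\R^d$. We fix a real even Schwartz function $\phi$ with $\widetilde\phi=1$ for $|\xi|\le\frac12$ and $\widetilde\phi=0$ for $|\xi|\ge1$, and put $\phi_L=L^{-d}\phi(\cdot/L)$.
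\end{itemize}
Maximal operators are interpolated by linearizing the supremum. Since $M_\Lambda$ and $\cM_\Lambda$ are contractions in the supremum norm, it suffices to treat $p<2$.

\subsection{Layout of the paper}
Section~\ref{sec:circle} recalls the circle method and rewrites it in terms of $\mu_\lambda$. Section~\ref{sec:local} estimates $\cM_\Lambda$ by an Euler product. Section~\ref{sec:sampling} proves the sampling inequality that carries maximal estimates from $\G$ to $\Z^d$. We apply it to the main term in Section~\ref{sec:main} and to the error term in Section~\ref{sec:error}, where Theorem~\ref{thm:localglobal} is proved. Section~\ref{sec:examples} constructs the examples and completes the other proofs. Section~\ref{sec:conclusion} lists what remains open.

\section{The Kloosterman refinement and the local measures}\label{sec:circle}

From now on $\Lambda$ is admissible. For $q\in\N$, $t\in\Z$ and $m\in\Z^d$ let
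\[
K(q,t;m):=\sum_{a\in(\Z/q\Z)^\times}e\Big(-\frac{at}q\Big)\,q^{-d}\sum_{b\in(\Z/q\Z)^d}e\Big(\frac{a|b|^2+b\cdot m}q\Big).
\]
The normalized Gauss sum over $b$ is at most $2^{d/2}q^{-d/2}$ in modulus. Plancherel's theorem in $t$ therefore gives
\begin{equation}\label{eq:gauss}
\sum_{t\bmod q}|K(q,t;m)|^2\le2^dq^{2-d}.
\end{equation}
We quote two results from \cite[Lemma 1 and (1.13)]{Magyar}; see also \cite[Section 2]{H1}.

\begin{approxformula}
Let $c_d=\pi^{d/2}/\Gamma(d/2)$. Let $\Psi$ be a smooth function supported in $[-\frac14,\frac14]^d$ and equal to $1$ on $[-\frac18,\frac18]^d$. For $d\ge4$, uniformly in $\xi$,
\[
r^{2-d}\sum_{|y|^2=\lambda}e(y\cdot\xi)
=c_d\sum_{q\le r}\sum_{m\in\Z^d}K(q,\lambda;m)\Psi(q\xi-m)\,\widetilde\sigma_r\Big(\xi-\frac mq\Big)+O\big(r^{\frac{3-d}2+\epsilon}\big).
\]
\end{approxformula}

\begin{weil}
If $q=2^iq_1$ with $q_1$ odd, then
\begin{equation}\label{eq:weil}
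|K(q,\lambda;m)|\lesssim q^{-\frac{d-1}2+\epsilon}\big(2^i\gcd(q_1,\lambda)\big)^{1/2}.
\end{equation}
\end{weil}

The moduli $q>X$ with a given value of $h=2^i\gcd(q_1,\lambda)$ contribute $O(h^{-1/2}X^{-1/2+\epsilon})$ to the sum of the right side of \eqref{eq:weil}. Hence
\begin{equation}\label{eq:tail}
\sum_{q>X}\sup_m|K(q,\lambda;m)|\lesssim\tau(\lambda)X^{-1/2+\epsilon}.
\end{equation}

Define the following function on $\G$:
\[
\kappa_{t,q}(x):=\sum_{a\in(\Z/q\Z)^\times}e\big(a(|x|^2-t)/q\big).
\]
It is multiplicative in $q$. Its Fourier coefficient at $\alpha$ is $K(q,t;q\alpha)$ if $\den\alpha\mid q$, and is zero otherwise. Moreover
\begin{equation}\label{eq:telescope}
\sum_{q\mid Q}\kappa_{t,q}=Q\,\one_{\{|x|^2\equiv t\bmod Q\}}.
\end{equation}
By \eqref{eq:tail}, the limit defining $\mu_\lambda$ exists. It is a product of probability measures $\mu_{\lambda,\pp}$ on $\Z_\pp^d$, and at the level of Fourier coefficients
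\begin{equation}\label{eq:mu}
\sing(\lambda)\,\mu_\lambda=\sum_{q\ge1}\kappa_{\lambda,q},
\qquad
\sing_\pp(\lambda)\,\mu_{\lambda,\pp}=\sum_{j\ge0}\kappa_{\lambda,\pp^j}.
\end{equation}
Here $\sing=\prod_\pp\sing_\pp$ is the singular series. It is classical that $\sing(\lambda)\gtrsim1$ and $\sing_\pp(\lambda)\gtrsim1$, uniformly in $\pp$ and in $\lambda\in\Lambda$; see \cite{Grosswald}. This is the only use of admissibility.

Bounding a supremum by a square function, we get from \eqref{eq:gauss} that
\begin{equation}\label{eq:kappaL2}
\Big\|\sup_t|F*\kappa_{t,q}|\Big\|_2\lesssim q^{1-d/2}\|F\|_2 .
\end{equation}

\begin{lemma}\label{lem:L2}
For $\lambda\in\Lambda$ we have $|\widehat\mu_\lambda(\alpha)|\lesssim(\den\alpha)^{-1/2}$. Also $\|\cM_\Lambda D_NF\|_2\lesssim N^{-1/3}\|F\|_2$.
\end{lemma}

\begin{proof}
The function $\Delta_qF$ depends only on the coordinates $x_\pp$ with $\pp\mid q$. So \eqref{eq:mu} gives
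\[
\Delta_qF*\mu_\lambda=\prod_{\pp\mid q}\sing_\pp(\lambda)^{-1}\sum_m\Delta_qF*\kappa_{\lambda,m},
\]
where $m$ runs over the multiples of $q$ having the same prime divisors as $q$. By \eqref{eq:kappaL2},
\[
\|\cM_\Lambda\Delta_qF\|_2\lesssim C^{\omega(q)}q^{1-d/2}\|\Delta_qF\|_2\lesssim q^{-1+\epsilon}\|\Delta_qF\|_2 .
\]
Taking $F$ to be a character proves the first claim. For the second, sum over the $q$ occurring in $D_N$ and use Cauchy--Schwarz and orthogonality.
\end{proof}

Put $\psi_\lambda:=\sigma_r*\phi_{\sqrt r}$. Let $B_{\lambda,N}$ be the convolution operator on $\Z^d$ with multiplier
\[
\widehat B_{\lambda,N}(\xi):=\sum_{\alpha\in\Q^d,\ \den\alpha\le N}\widehat\mu_\lambda(\alpha)\,\widetilde\psi_\lambda(\xi-\alpha).
\]

\begin{lemma}\label{lem:approx}
If $\lambda\in\Lambda$ and $1\le N\le r^{1/9}$, then $|\widehat A_\lambda-\widehat B_{\lambda,N}|\lesssim N^{-1/2}$ everywhere. In particular,
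\begin{equation}\label{eq:equi}
|\widehat A_\lambda(\alpha)-\widehat\mu_\lambda(\alpha)|\lesssim r^{-1/18}\qquad\text{if }\den\alpha\le r^{1/9}.
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $r$ is large. Let $X=r^{1/8}$. By \eqref{eq:tail}, the terms $q>X$ in the Approximation Formula contribute $O(r^{-1/17})$.

For $q\le X$, replace $\Psi(q\xi-m)$ by $\widetilde\phi(\sqrt r(\xi-m/q))$. The two cutoffs agree when $|\xi-m/q|\le\frac12r^{-1/2}$, and elsewhere $|\widetilde\sigma_r(\xi-m/q)|\lesssim r^{-(d-1)/4}$. So the total cost is $O(Xr^{-3/4})$.

Now collect the terms according to $\alpha=m/q$. The functions $\widetilde\psi_\lambda(\cdot-\alpha)$ with $\den\alpha\le X$ have disjoint supports. By \eqref{eq:mu} and \eqref{eq:tail}, the coefficient of each is $c_d\sing(\lambda)\widehat\mu_\lambda(\alpha)+O(r^{-1/17})$. Thus
\[
Z\widehat A_\lambda=c_d\sing(\lambda)\widehat B_{\lambda,X}+O(r^{-1/17}),\qquad Z:=r^{2-d}\#\{y:|y|^2=\lambda\}.
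\]
At $\xi=0$ this says that $Z=c_d\sing(\lambda)+O(r^{-1/17})$. Since $|\widehat A_\lambda|\le1$ and $\sing(\lambda)\gtrsim1$, we obtain $\widehat A_\lambda=\widehat B_{\lambda,X}+O(r^{-1/17})$. Finally, Lemma~\ref{lem:L2} and the disjointness of the supports give $|\widehat B_{\lambda,X}-\widehat B_{\lambda,N}|\lesssim N^{-1/2}$.
\end{proof}

\begin{rem}\label{rem:periodic}
A strong or weak type $(p,p)$ inequality for $M_\Lambda$ implies the same inequality on $\G$ for periodic functions $F$. To see this, restrict the supremum to a finite subset of $\Lambda$, apply the inequality to $F\one_{[-T,T]^d}$, let $T\to\infty$, and then exhaust $\Lambda$.
\end{rem}

\section{The local maximal function}\label{sec:local}

Lacunarity is not used in this section. Fix $1<p<2$. For a prime power $q$, let $a(q)$ be the $L^p(\G)$ operator norm of $F\mapsto\sup_{\lambda\in\Lambda}|F*\kappa_{\lambda,q}|$. Put $a_\pp:=\sum_{j\ge1}a(\pp^j)$.

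\begin{lemma}\label{lem:onemodulus}
For every prime power $q$,
\begin{equation}\label{eq:A}
a(q)^{p'}\lesssim n_\Lambda(q)^{p'-2}q^{2-d}.
\end{equation}
If $q$ is odd and $\gcd(\lambda,q)\le g$ for all $\lambda\in\Lambda$, then also
\begin{equation}\label{eq:B}
a(q)^{p'}\lesssim n_\Lambda(q)^{p'-1}\,g\,q^{1-d+\epsilon}.
\end{equation}
Both bounds hold with the same constants for all subsets of $\Lambda$.
\end{lemma}

\begin{proof}
Integrating \eqref{eq:telescope} and using \eqref{eq:gauss}, we find for prime powers $q$ that
\begin{equation}\label{eq:volume}
\big|\{x\in\G:|x|^2\equiv t\bmod q\}\big|\lesssim q^{-1}.
\end{equation}
By \eqref{eq:telescope} again, $\|\kappa_{t,q}\|_1\lesssim1$. So the operator has $L^1$ norm $O(n_\Lambda(q))$. Its $L^2$ norm is $O(q^{1-d/2})$ by \eqref{eq:kappaL2}. In the second case, \eqref{eq:weil} and a square function bound the $L^2$ norm by $O\big((n_\Lambda(q)\,g\,q^{1-d+\epsilon})^{1/2}\big)$. Interpolation bounds $a(q)^{p'}$ by the $(p'-2)$th power of the $L^1$ norm times the square of the $L^2$ norm.
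\end{proof}

The triangle inequality bounds the factor of $\cM_\Lambda$ at $\pp$ by $1+O(a_\pp)$. Uniform convexity replaces $a_\pp$ by $a_\pp^{p'}$.

\begin{prop}\label{prop:euler}
If $\sum_\pp a_\pp^{p'}<\infty$, then $\cM_\Lambda$ is bounded on $L^p(\G)$.
\end{prop}

\begin{proof}
Let $\cM_\pp F=\sup_{\lambda\in\Lambda}|F*\mu_{\lambda,\pp}|$, acting on $\Z_\pp^d$. A locally constant function on $\G$ depends on finitely many coordinates, and $\cM_\Lambda$ is dominated on it by the composition of the corresponding $\cM_\pp$. By Fubini's theorem it suffices to show that $\prod_\pp\|\cM_\pp\|_{p\to p}<\infty$.

Let $TF=\sum_{j\ge1}\sup_\lambda|F*\kappa_{\lambda,\pp^j}|$. Then $\|T\|_{p\to p}\le a_\pp$, and $\|T\|_{2\to2}\lesssim\pp^{-1}$ by \eqref{eq:kappaL2}. Take $F\ge0$ with $\int F=1$. By \eqref{eq:mu},
\[
\cM_\pp F\le1+C\,T(F-1).
\]
Thus each $\cM_\pp$ is bounded, and we may assume that $\pp$ is so large that $Ca_\pp\le\frac13$. If $\|F\|_p\ge2$, then $\|\cM_\pp F\|_p\le1+\frac13(\|F\|_p+1)\le\|F\|_p$.

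Suppose that $\|F\|_p<2$. Write $F-1=u+v$, where $u=(F-1)\one_{\{F\le2\}}$. For $z\ge0$ we have
\[
z^p-1-p(z-1)\gtrsim\min(|z-1|^2,|z-1|^p).
\]
Integrating this with $z=F$, and using $1\le\|F\|_p<2$, gives
\[
\|F\|_p\ge1+c\big(\|u\|_2^2+\|v\|_p^p\big).
\]
By Young's inequality,
\[
\|\cM_\pp F\|_p\le1+C'\pp^{-1}\|u\|_2+Ca_\pp\|v\|_p\le\|F\|_p+O(\pp^{-2}+a_\pp^{p'}).
\]
Hence $\|\cM_\pp\|_{p\to p}\le1+O(\pp^{-2}+a_\pp^{p'})$, and the product converges.
\end{proof}

\begin{prop}\label{prop:local}
With $\delta=\delta(\Lambda)$ we have
\[
1+\frac\delta{d-1}\le\ploc(\Lambda)\le1+\frac\delta{d-2}<2.
\]
Under the hypotheses on the primes in Corollary~\ref{cor:goodbad}, $\ploc(\Lambda)\le\frac{d-s}{d-s-1}$.
\end{prop}

\begin{proof}
For the lower bound, let $q$ be a prime power and $F=q^d\one_{q\G}$, so that $\|F\|_p^p=q^{d(p-1)}$. The function $F*\mu_\lambda$ has integral $1$ and is supported where $|x|^2\equiv\lambda\bmod q$. By \eqref{eq:volume} and H\"older's inequality, $\|F*\mu_\lambda\|_p^p\gtrsim q^{p-1}$. Different residues give disjoint supports. So boundedness on $L^p$ forces $n_\Lambda(q)\lesssim q^{(d-1)(p-1)}$.

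For the upper bound, let $1+\frac\delta{d-2}<p<2$, so that $\delta(p'-1)<d-2$. There is $\eta\in(0,1)$ such that $n_\Lambda(q)^{p'-1}\lesssim q^{d-2-2\eta}$ for all prime powers $q$. Let $q=\pp^j$ be odd. Apply \eqref{eq:A} to the $\lambda$ divisible by $q$, which lie in a single class. Apply \eqref{eq:B} with $g=q/\pp$ to the others. This gives
\[
a(q)^{p'}\lesssim q^{2-d}+\pp^{-1}q^{-\eta}\lesssim\pp^{-1}q^{-\eta}.
\]
For $\pp=2$ the same bound follows from \eqref{eq:A}. Hence $a_\pp^{p'}\lesssim\pp^{-1-\eta}$, and Proposition~\ref{prop:euler} applies.

For the last claim, let $2<p'<d-s$. At a bad prime, \eqref{eq:A} gives $a(\pp^j)^{p'}\lesssim\pp^{j(p'-d)}$, so $a_\pp^{p'}\lesssim\pp^{-s}$. At any other prime $n_\Lambda(\pp^j)\lesssim\pp^{j-1+\epsilon}$. Then \eqref{eq:A} gives $a(\pp^j)^{p'}\lesssim\pp^{(j-1)(p'-d)+2-d+\epsilon}$, so $a_\pp^{p'}\lesssim\pp^{2-d+\epsilon}$. Again Proposition~\ref{prop:euler} applies.
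\end{proof}

\section{A sampling inequality for maximal functions}\label{sec:sampling}

A \emph{box of width $L$} is a product $I$ of $d$ intervals in $\Z$, each with at least $L$ elements. We write $\nu_I$ for the uniform probability measure on $I$, viewed as a measure on $\G$.

\begin{prop}\label{prop:sampling}
Let $1<p<\infty$ and $b,\epsilon>0$. There is $J\in\N$ with the following property. Let $N\ge2$, let $\{u_k\}$ be a family of at most $N^b$ functions in $\cP_N$, and let $I$ be a box of width $N^J$. Then
\[
\Big\|\max_k|u_k|\Big\|_{L^p(\nu_I)}\lesssim_{p,b,\epsilon}N^\epsilon\Big\|\max_k|u_k|\Big\|_{L^p(\G)}.
\]
\end{prop}

The point is that $I$ may be far smaller than the common period of the $u_k$. For boxes wider than that period, such an inequality underlies the transference principle of \cite{MSW}. For Hilbert space norms in place of the maximum, results of this kind belong to Ionescu--Wainger theory \cite{IW,Tao,KMPWW}.

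\subsection{Preliminaries}
The space $\cP_N$ has at most $N^{d+1}$ frequencies, so
\begin{equation}\label{eq:bernstein}
\|u\|_\infty\le N^{d+1}\|u\|_1\qquad(u\in\cP_N).
\end{equation}
A \emph{coset of modulus $m$} is a set $P=a+m\G$ with $a\in\Z^d$. Its measure is $|P|=m^{-d}$. The operator $\E_m=\sum_{q\mid m}\Delta_q$ averages over these cosets. For a complex measure $H$ on $\G$, define its rescaled restriction to $P$ by
\[
H_P(\Omega):=m^dH(a+m\Omega).
\]
Changing $a$ within $P$ only translates $H_P$.

If $I$ has width $L$ and $m\le L$, then
\begin{equation}\label{eq:box}
\nu_I(P)\le2^d|P|\quad\text{and}\quad(\nu_I)_P\le2^d\nu_{I'},
\end{equation}
where $I'=\{y\in\Z^d:a+my\in I\}$ has width $\lfloor L/m\rfloor$. Also $|\widehat\nu_I(\alpha)|\le\den(\alpha)/L$ for $\alpha\ne0$. If $u\in\cP_N$ and $s$ is an even integer, then $|u|^s\in\cP_{N^s}$. Expanding $|u|^s$ in characters therefore gives
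\begin{equation}\label{eq:even}
\int|u|^s\,d\nu_I\le2\int_\G|u|^s\qquad\text{if }L\ge N^{s(d+2)}.
\end{equation}

\begin{lemma}\label{lem:carleson}
For $q\le X$, let $v_q\ge0$ be a $q$-periodic function. Suppose that $\sum_{q:\,m\mid q}\E_mv_q\le1$ for every $m$. Then $\|\sum_qv_q\|_s\lesssim_{s,\epsilon}X^\epsilon$ for every $s\in\N$.
\end{lemma}

\begin{proof}
Let $v=\sum_qv_q$. Since $\E_mv_q=\E_{\gcd(m,q)}v_q$, grouping the terms by $\gcd(m,q)$ gives $\E_mv\le\tau(m)$. For $j<s$, a product $v_{q_1}\cdots v_{q_j}$ has a period $m\le X^s$. Hence
\[
\int v_{q_1}\cdots v_{q_j}\,v\le\max_{m\le X^s}\tau(m)\int v_{q_1}\cdots v_{q_j}.
\]
Summing over $q_1,\dots,q_j$ and iterating gives $\|v\|_s\le\max_{m\le X^s}\tau(m)$.
\end{proof}

\subsection{Moments of the projection $\Pi_N$}
For a complex measure $H$ and real $N\ge1$, put
\[
V_N(H):=\max_{m\le N}\ \max_{P\text{ of modulus }m}\|\Pi_{N/m}H_P\|_2 .
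\]
If $P$ has modulus $m\le N$, then $V_{N/m}(H_P)\le V_N(H)$.

\begin{lemma}\label{lem:moments}
For every even integer $s\ge2$ we have $\|\Pi_NH\|_s\lesssim_{s,\epsilon}N^\epsilon V_N(H)$.
\end{lemma}

\begin{proof}
Write $h_q=\Delta_qH$ for $q\le N$. We first show that
\begin{equation}\label{eq:square}
\Big\|\sum_qh_q\Big\|_s\lesssim N^\epsilon\Big\|\sum_q|h_q|^2\Big\|_{s/2}^{1/2},
\end{equation}
by a standard symmetrization; compare \cite{Bourgain}. Let $x,y$ be independent uniform points of $\G$. For a set $T$ of primes up to $N$, let $z_T$ have coordinates $y_\pp$ for $\pp\in T$ and $x_\pp$ otherwise. Averaging over all such $T$, define
\[
Y_q(x,y):=2^{\omega(q)}\Avg_T(-1)^{\#\{\pp\in T:\,\pp\mid q\}}h_q(z_T).
\]
The function $h_q$ depends only on the coordinates with $\pp\mid q$, and it has mean zero in each of them. So $\int Y_q\,dy=h_q(x)$, and hence $\|\sum h_q\|_s\le\|\sum Y_q\|_s$.

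Exchanging $x_\pp$ and $y_\pp$ changes the sign of $Y_q$ if $\pp\mid q$, and fixes $Y_q$ otherwise. So we may multiply each $Y_q$ by $\prod_{\pp\mid q}\varepsilon_\pp$, with independent random signs $\varepsilon_\pp$, without changing $\|\sum Y_q\|_s$. The resulting multilinear polynomial in the signs has degree at most $w=\max_{q\le N}\omega(q)$. By Bonami's inequality \cite{Bonami}, its $L^s$ norm in the signs is at most $(s-1)^{w/2}$ times its $L^2$ norm. The number of $q\le N$ with a given set $S$ of prime divisors is at most
\[
\sum_q(N/q)^\epsilon=N^\epsilon\prod_{\pp\in S}(\pp^\epsilon-1)^{-1}\lesssim N^\epsilon,
\]
where the sum runs over all $q$ with that set of prime divisors. So Cauchy--Schwarz gives $\|\sum Y_q\|_s\lesssim N^\epsilon\|\sum|Y_q|^2\|_{s/2}^{1/2}$. Finally $|Y_q|^2\le4^w\Avg_T|h_q(z_T)|^2$, and each $z_T$ is uniform on $\G$. Minkowski's inequality now yields \eqref{eq:square}.

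Next we verify the hypothesis of Lemma~\ref{lem:carleson} for a multiple of $|h_q|^2$. By M\"obius inversion, $\Delta_q=\sum_f(-1)^{\omega(f)}\E_{q/f}$, where $f$ runs over the squarefree divisors of $q$. Let $q=mk$, and separate the primes of $f$ that divide $k$ from those that do not. We obtain
\[
h_{mk}(a+my)=\sum_{\substack{f\mid m\text{ squarefree}\\ \gcd(f,k)=1}}(-1)^{\omega(f)}\,(\Delta_kH_{P_f})(fy),\qquad P_f:=a+\tfrac mf\G .
\]
Multiplication by such an $f$ permutes the classes modulo $k$. Hence
\[
\sum_{k\le N/m}\E_m|h_{mk}|^2(a)\le\tau(m)\sum_{f\mid m}\sum_{k\le N/m}\|\Delta_kH_{P_f}\|_2^2\le\tau(m)^2V_N(H)^2 .
\]
Lemma~\ref{lem:carleson} gives $\|\sum|h_q|^2\|_{s/2}\lesssim N^\epsilon V_N(H)^2$. Together with \eqref{eq:square}, this proves the lemma.
\end{proof}

We draw two consequences. The first is a form of the Ionescu--Wainger theorem for canonical fractions, due to Kosz, Mirek, Peluse, Wan and Wright \cite{KMPWW}. The second is an $L^p$ relative of the arithmetic level-$d$ inequality of Green and Sawhney \cite{GS}.

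\begin{lemma}\label{lem:projection}
For $1<p<\infty$ we have $\|\Pi_NF\|_p\lesssim N^\epsilon\|F\|_p$.
\end{lemma}

\begin{proof}
By duality we may take $p>2$. Since $V_N(F)\le\|F\|_\infty$, Lemma~\ref{lem:moments} bounds $\Pi_N$ from $L^\infty$ to $L^s$ by $O(N^\epsilon)$. Interpolating with the $L^2$ bound gives $\|\Pi_NF\|_{p_1}\lesssim N^\epsilon\|F\|_p$, where $p_1<p$ and $p_1\to p$ as $s\to\infty$. By \eqref{eq:bernstein}, $\|\Pi_NF\|_p\le N^{(d+1)(1-p_1/p)}\|\Pi_NF\|_{p_1}$. Now take $s$ large.
\end{proof}

\begin{lemma}\label{lem:level}
Let $1<p<\infty$ and $b,\epsilon>0$. There is $J$ with the following property. Let $N\ge2$, let $I$ be a box of width $N^J$, and let $H$ be a complex measure such that
\[
|H|\le N^b\nu_I,\qquad |H|(P)\le|P|\quad\text{for all cosets $P$ of modulus at most $N$}.
\]
Then $\|\Pi_NH\|_p\lesssim_{p,b,\epsilon}N^\epsilon$.
\end{lemma}

\begin{proof}
Choose an even integer $s\ge\max(p,b/\epsilon)$ and put $J=s(d+2)+1$. Let $P$, of modulus $m$, attain the maximum $V=V_N(H)$, and let $u=\Pi_{N/m}H_P$. The measure $|H_P|$ has mass at most $1$. By H\"older's inequality, \eqref{eq:box}, \eqref{eq:even} and Lemma~\ref{lem:moments},
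\[
V^2=\int\overline u\,dH_P\le\Big(\int|u|^s\,d|H_P|\Big)^{1/s}\lesssim N^{b/s}\|u\|_s\lesssim N^{2\epsilon}V .
\]
So $V\lesssim N^{2\epsilon}$. Lemma~\ref{lem:moments} then gives $\|\Pi_NH\|_s\lesssim N^{3\epsilon}$, which suffices as $\epsilon$ is arbitrary.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:sampling}}
We cut a level set into pieces, each of which is well spread inside some coset. This device is borrowed from the density-restoring partitions of \cite{GPW}.

Let $u^*=\max_k|u_k|$ and $\nu=\nu_I$, and normalize so that $\|u^*\|_{L^p(\G)}=1$. By \eqref{eq:bernstein}, $u^*\le N^{d+1}$. Summing over dyadic levels, we see that it suffices to prove
\begin{equation}\label{eq:weak}
t^p\,\nu(u^*>t)\lesssim N^{O(\eta)}\qquad(1\le t\le N^{d+1})
\end{equation}
for each small $\eta>0$, with $J$ depending on $\eta$. Put
\[
\beta=N^{-b-(d+1)p},\qquad X=(2^d/\beta)^{1/\eta}.
\]
Both $X$ and $1/\beta$ are bounded by fixed powers of $N$. We take $J$ so large that $N^J\ge XN$ and that Lemma~\ref{lem:level} applies below to boxes of width $\lfloor N^J/X\rfloor$.

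Partition $\{x\in I:u^*(x)>t\}$ into sets indexed by $k$, with $|u_k|>t$ on the $k$th set. Treat each of these sets as follows. As long as its remaining part $\Omega$ has $\nu(\Omega)\ge\beta$, choose a coset $P$ of modulus $m\le N^J$ that maximizes
\[
m^{-\eta}\,\nu(\Omega\cap P)/|P|,
\]
and remove the piece $\Omega\cap P$. The parts left at the end have total measure at most $N^b\beta$, so they contribute at most $1$ to \eqref{eq:weak}.

Denote the removed pieces by $\Omega_j$. They are disjoint. Each lies in its coset $P_j=a_j+m_j\G$ and comes with an index $k_j$. Let $\rho_j=\nu(\Omega_j)/|P_j|$. Comparing $P_j$ with the coset $\G$ and using \eqref{eq:box}, we get $\beta m_j^\eta\le\rho_j\le2^d$. In particular $m_j\le X$. Comparing $P_j$ with its subcosets, we get
\begin{equation}\label{eq:spread}
\nu(\Omega_j\cap P)\le N^\eta\rho_j|P|\qquad\text{for }P\subset P_j\text{ of modulus at most }m_jN.
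\end{equation}

Fix $j$, and let $\theta=\overline{u_{k_j}}/|u_{k_j}|$ on $\Omega_j$. Consider the measure
\[
H=N^{-\eta}\rho_j^{-1}\big(\theta\one_{\Omega_j}\nu\big)_{P_j}.
\]
By \eqref{eq:spread}, $|H|(P)\le|P|$ for all cosets of modulus at most $N$. By \eqref{eq:box}, $|H|\le2^d\beta^{-1}\nu_{I'}$ for a box $I'$ of width $\lfloor N^J/X\rfloor$. So Lemma~\ref{lem:level} gives $\|\Pi_NH\|_{p'}\lesssim N^\eta$. The function $u(y)=u_{k_j}(a_j+m_jy)$ lies in $\cP_N$, and therefore
\[
N^{-\eta}t\le\int u\,dH=\int_\G u\,\Pi_NH\lesssim N^\eta\Big(\frac1{|P_j|}\int_{P_j}(u^*)^p\Big)^{1/p}.
\]
Raise this to the power $p$, multiply by $\nu(\Omega_j)$ and sum over $j$. This gives
\begin{equation}\label{eq:weighted}
t^p\sum_j\nu(\Omega_j)\lesssim N^{2p\eta}\int_\G(u^*)^p\,v,\qquad v:=\sum_j\rho_j\one_{P_j}.
\end{equation}

Let $v_q$ be the part of $v$ with $m_j=q$. On a coset $P$ of modulus $m\le X$, the disjointness of the $\Omega_j$ and \eqref{eq:box} give
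\[
\sum_{q:\,m\mid q}\E_mv_q=\frac1{|P|}\sum_{j:\,P_j\subset P}\nu(\Omega_j)\le\frac{\nu(P)}{|P|}\le2^d .
\]
Since $X$ is bounded by a fixed power of $N$, Lemma~\ref{lem:carleson} gives $\|v\|_s\lesssim N^\eta$ for each fixed $s$. Also $\|(u^*)^p\|_{s'}\le\|u^*\|_\infty^{p/s}\le N^\eta$ once $s\ge(d+1)p/\eta$. So the integral in \eqref{eq:weighted} is $O(N^{2\eta})$, which proves \eqref{eq:weak}. \qed

\section{The main term}\label{sec:main}

In this section and the next, $\Lambda$ is admissible and lacunary. We begin by turning a bound for $\cM_\Lambda$ into decay.

\begin{lemma}\label{lem:decay}
Let $1<p_0<p<2$. Suppose that $\|\cM_\Lambda u\|_{p_0}\lesssim_\epsilon N^\epsilon\|u\|_{p_0}$ for all $N\ge2$ and $u\in\cP_N$. Then there is $c=c(p_0,p)>0$ such that
\begin{equation}\label{eq:decay}
\|\cM_\Lambda D_NF\|_p\lesssim N^{-c}\|F\|_p .
\end{equation}
In particular, $\cM_\Lambda$ is bounded on $L^p(\G)$.
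\end{lemma}

\begin{proof}
By Lemma~\ref{lem:projection}, $\cM_\Lambda D_N$ has $L^{p_0}$ norm $O(N^\epsilon)$. Interpolate with Lemma~\ref{lem:L2}, and then sum over dyadic $N$.
\end{proof}

Next we add the real variable, following the adelic point of view of \cite{Tao}. Let $\mathbb A=\R^d\times\G$. For integers $N\ge2$ and $L\ge1$, and for finitely supported $f$ on $\Z^d$, define
\[
\cL_{N,L}f(y,x):=\sum_{n\in\Z^d}f(n)\,\phi_L(y-n)\sum_{\den\alpha\le N}e(\alpha\cdot(x-n)).
\]
If $\sqrt r\ge2L$, then $\phi_L*\psi_\lambda=\psi_\lambda$. In that case Poisson summation gives
\begin{equation}\label{eq:lift}
B_{\lambda,N}f(n)=\big(\cL_{N,L}f*(\psi_\lambda\otimes\mu_\lambda)\big)(n,n).
\end{equation}

\begin{lemma}\label{lem:adelic}
Let $1<p<\infty$ and $\epsilon>0$. The following holds for all sufficiently large $J$ and all $L\ge N^J$.
\begin{enumerate}
\item Let $F_k\in L^p(\mathbb A)$ belong to $\cP_N$ in the variable $x$ and have Fourier support in $\{|\xi|\le1/L\}$ in the variable $y$. Suppose that there are at most $N^2$ of them, or that $L\ge N!$. Then
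\[
\Big\|\sup_k|F_k(n,n)|\Big\|_{\ell^p(\Z^d)}\lesssim N^\epsilon\Big\|\sup_k|F_k|\Big\|_{L^p(\mathbb A)}.
\]
\item $\|\cL_{N,L}f\|_{L^p(\mathbb A)}\lesssim N^\epsilon\|f\|_{\ell^p}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F^*=\sup_k|F_k|$. Convolution with $\phi_{L/2}$ in $y$ reproduces each $F_k$. So H\"older's inequality gives
\[
F^*(n,n)^p\lesssim\int_{\R^d}|\phi_{L/2}(n-y)|\,F^*(y,n)^p\,dy .
\]
Tile $\Z^d$ by cubes $I$ of side $L$. For each $y$ and each $I$ we have
\[
\int F^*(y,\cdot)^p\,d\nu_I\lesssim N^{p\epsilon}\int_\G F^*(y,\cdot)^p .
\]
In the first case this is Proposition~\ref{prop:sampling}. In the second it follows from \eqref{eq:box}, because $F^*(y,\cdot)$ has period $N!$. Since $\sum_IL^d\max_{n\in I}|\phi_{L/2}(n-y)|\lesssim1$ uniformly in $y$, part (1) follows.

The adjoint of $\cL_{N,L}$ sends $F$ to $n\mapsto(\phi_L*\Pi_NF)(n,n)$. So part (2) follows from part (1) and Lemma~\ref{lem:projection}, both with exponent $p'$ and with $\epsilon/2$.
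\end{proof}

Now fix exponents $\ploc(\Lambda)<p_0<p<2$, as Proposition~\ref{prop:local} permits. Then \eqref{eq:decay} holds. Fix $\epsilon>0$, small in terms of $p_0$ and $p$. Fix an integer $J\ge5$ for which Lemma~\ref{lem:adelic} holds at both exponents.

Let $N_\lambda$ be the largest power of $2$ with $2N_\lambda^J\le\sqrt r$. After discarding finitely many $\lambda$, we may assume that $N_\lambda\ge2$. We decompose
\[
A_\lambda=B_{\lambda,N_\lambda}+E_\lambda .
\]

\begin{prop}\label{prop:main}
We have $\big\|\sup_{\lambda\in\Lambda}|B_{\lambda,N_\lambda}f|\big\|_{\ell^p}\lesssim\|f\|_{\ell^p}$.
\end{prop}

\begin{proof}
Put $C_{\lambda,2}=B_{\lambda,2}$ and $C_{\lambda,N}=B_{\lambda,N}-B_{\lambda,N/2}$ for dyadic $N\ge4$. Then $B_{\lambda,N_\lambda}$ is the sum of the $C_{\lambda,N}$ over dyadic $N\le N_\lambda$.

Fix $N$, and split the $\lambda$ with $N_\lambda\ge N$ into groups. One group consists of those with $\sqrt r\ge2N^JN!$, and for it we take $L=N^JN!$. By lacunarity, the remaining $\lambda$ number $O(\log(N^JN!))=O(N^2)$. Split them into $O(1)$ groups of size at most $N^2$, and for these take $L=N^J$.

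Let $\Lambda'$ be one of the groups and let $F=D_N\cL_{N,L}f$, where $D_N$ acts in $x$. By \eqref{eq:lift} and Lemma~\ref{lem:adelic}(1),
\[
\Big\|\sup_{\lambda\in\Lambda'}|C_{\lambda,N}f|\Big\|_{\ell^p}\lesssim N^\epsilon\Big\|\sup_{\lambda\in\Lambda'}|F*(\psi_\lambda\otimes\mu_\lambda)|\Big\|_{L^p(\mathbb A)}.
\]
The supremum on the right is at most a constant times $M_{\mathrm{lac}}M_{\mathrm{HL}}\cM_\Lambda F$. Here $\cM_\Lambda$ acts in $x$. The Hardy--Littlewood maximal operator $M_{\mathrm{HL}}$ and the Euclidean lacunary operator $M_{\mathrm{lac}}h=\sup_{\lambda\in\Lambda}\sigma_r*|h|$ act in $y$, and both are bounded on $L^p(\R^d)$. By \eqref{eq:decay} and Lemma~\ref{lem:adelic}(2), the right side is $O(N^{2\epsilon-c}\|f\|_{\ell^p})$. This is summable over dyadic $N$, since $\epsilon$ is small.
\end{proof}

\section{The error term}\label{sec:error}

We keep the parameters of the previous section.

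\begin{prop}\label{prop:error}
We have $\sum_{\lambda\in\Lambda}\|E_\lambda\|_{p\to p}<\infty$.
\end{prop}

\begin{proof}
Since $N_\lambda\le r^{1/9}$, Lemma~\ref{lem:approx} gives $\|E_\lambda\|_{2\to2}\lesssim N_\lambda^{-1/2}$. The measure $\psi_\lambda\otimes\mu_\lambda$ has bounded total variation. So \eqref{eq:lift} and Lemma~\ref{lem:adelic}, with $L=N_\lambda^J$, give $\|B_{\lambda,N_\lambda}\|_{p_0\to p_0}\lesssim N_\lambda^{2\epsilon}$. The same bound holds for $E_\lambda$, because $A_\lambda$ is a contraction.

As $\epsilon$ is small in terms of $p_0$ and $p$, interpolation gives $\|E_\lambda\|_{p\to p}\lesssim N_\lambda^{-c'}$ for some $c'>0$. Finally $N_\lambda\gtrsim r^{1/(2J)}$, so the sum converges by lacunarity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:localglobal}]
Propositions~\ref{prop:main} and~\ref{prop:error} show that $p(\Lambda)\le\ploc(\Lambda)<2$.

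Conversely, suppose that $M_\Lambda$ is bounded on $\ell^{p_0}$ with $1<p_0<2$. Let $N\ge2$ and $u\in\cP_N$. If $r\ge N^{18(d+1)}$, then \eqref{eq:equi} gives
\[
\|A_\lambda u-u*\mu_\lambda\|_\infty\lesssim N^{d+1}r^{-1/18}\|u\|_1\le\|u\|_{p_0}.
\]
Only $O(\log N)$ elements of $\Lambda$ have smaller radius, and each $\mu_\lambda$ is a probability measure. By Remark~\ref{rem:periodic}, $\|\cM_\Lambda u\|_{p_0}\lesssim(\log N)\|u\|_{p_0}$. Lemma~\ref{lem:decay} now gives $\ploc(\Lambda)\le p_0$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:sharp} and~\ref{thm:dimension}}\label{sec:examples}

Theorem~\ref{thm:localglobal} and Proposition~\ref{prop:local} give the boundedness assertions of Theorem~\ref{thm:sharp} and Corollary~\ref{cor:goodbad}, and both inequalities of Theorem~\ref{thm:dimension}. It remains to give the examples.

\subsection{An obstruction from many primes}

\begin{prop}\label{prop:obstruction}
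Let $\Lambda$ be admissible, not necessarily lacunary, and let $1<p\le2$. For each odd prime $\pp$, let $\Gamma_\pp\subset(\Z/\pp\Z)^\times$ have $n_\pp\ge1$ elements. Suppose that every finite system of congruences $\lambda\equiv t_\pp\bmod\pp$, with distinct odd primes $\pp$ and with $t_\pp\in\Gamma_\pp$, has infinitely many solutions in $\Lambda$. If
\[
\sum_\pp\gamma_\pp=\infty,\qquad\text{where }\gamma_\pp:=n_\pp^{p'-1}\pp^{1-d},
\]
then $M_\Lambda$ is not of weak type $(p,p)$.
\end{prop}

\begin{proof}
Fix $\theta>0$ with $8\theta^p\le\theta/12$. The primes with $n_\pp$ below any fixed bound contribute a finite amount to the series. So we may restrict attention to large primes for which $b_\pp:=\theta n_\pp^{p'-1}\ge1$.

For $t\in\Gamma_\pp$, the sphere $S_t=\{x\in(\Z/\pp\Z)^d:|x|^2=t\}$ has between $\frac12\pp^{d-1}$ and $2\pp^{d-1}$ points. Let $\varsigma_t$ be its uniform probability measure, and let $S=\bigcup_{t\in\Gamma_\pp}S_t$. We spread $S$ out by random translations, as in \cite{Stein61}. Let $U$ consist of $\lceil\pp/n_\pp\rceil$ independent uniform points of $(\Z/\pp\Z)^d$. A given point lies outside $U+S$ with probability at most $e^{-1/2}<\frac23$. So we may fix $U$ with
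\[
\#U\le2\pp/n_\pp,\qquad\#(U+S)\ge\tfrac13\pp^d .
\]
Put $F_\pp=1+b_\pp\one_U$ and $F_\pp^*=\max_{t\in\Gamma_\pp}F_\pp*\varsigma_t$. Then $F_\pp^*\ge1$ everywhere, and $F_\pp^*\ge1+\frac12b_\pp\pp^{1-d}$ on $U+S$. Using normalized counting measure and the identity $(p'-1)p=p'$, we get
\[
\|F_\pp^*\|_1\ge1+\frac{\theta\gamma_\pp}6,
\qquad
\|F_\pp\|_p\le\|F_\pp\|_p^p\le1+(2b_\pp)^p\,\frac{2\pp^{1-d}}{n_\pp}\le1+\frac{\theta\gamma_\pp}{12}.
\]
Hence $\|F_\pp^*\|_1/\|F_\pp\|_p\ge1+c\min(\gamma_\pp,1)$ with $c>0$ independent of $\pp$.

Let $F=\prod F_\pp$, the product being over a finite set of these primes. Suppose that $\lambda\equiv t_\pp\bmod\pp$ for each of them. By Hensel's lemma, $\mu_{\lambda,\pp}$ reduces modulo $\pp$ to $\varsigma_{t_\pp}$, so $F*\mu_\lambda=\prod F_\pp*\varsigma_{t_\pp}$. By \eqref{eq:equi}, $A_\lambda F$ tends to this function as $\lambda\to\infty$ through such solutions. At each point we may choose the $t_\pp$ independently of one another, so $M_\Lambda F\ge\prod F_\pp^*$. Therefore
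\[
\frac{\|M_\Lambda F\|_{L^1(\G)}}{\|F\|_{L^p(\G)}}\ge\prod_\pp\big(1+c\min(\gamma_\pp,1)\big),
\]
and the right side is unbounded as the set of primes grows. A weak type $(p,p)$ inequality would bound the left side, by Remark~\ref{rem:periodic} and the embedding $L^{p,\infty}(\G)\subset L^1(\G)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
The numbers $m_k!+2k+1$ are odd and form a lacunary sequence. Modulo an odd integer $Q$ they are eventually congruent to $2k+1$, so they meet every class infinitely often. Apply Proposition~\ref{prop:obstruction} with $n_\pp=\pp-1$ and $p'=d-1$. Then $\gamma_\pp\gtrsim1/\pp$, so the weak type bound fails at $p=\frac{d-1}{d-2}$. By interpolation with $\ell^\infty$, it also fails for every smaller $p$.
\end{proof}

\subsection{Sequences with prescribed residues}
Let $\Gamma=\prod_\pp\Gamma_\pp$ be a product of nonempty compact sets $\Gamma_\pp\subset\Z_\pp^\times$. Choose points $t_k\in\Gamma$ that visit every nonempty relatively open subset of $\Gamma$ infinitely often. Then choose positive integers $\lambda_k\equiv t_k\bmod(3^k)!$, growing as fast as we wish and at least lacunarily. Every $\lambda_k$ is coprime to $6$, so $\Lambda=\{\lambda_k\}$ is admissible. It meets each class of $\Gamma\bmod q$ infinitely often, and
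\begin{equation}\label{eq:count}
n_\Lambda(q)=\#(\Gamma\bmod q)+O(\log q).
\end{equation}
In particular, the hypothesis on congruences in Proposition~\ref{prop:obstruction} holds for the reductions $\Gamma_\pp\bmod\pp$.

\begin{proof}[Proof of Theorem~\ref{thm:dimension}]
Taking $\Gamma=\{1\}$ settles the case $\delta=0$. Let $0<\delta\le1$.

For the upper bound, take $\Gamma_\pp=\{1,\dots,\lceil(\pp-1)^\delta\rceil\}$. Then $\delta(\Lambda)=\delta$ by \eqref{eq:count}. At $p=1+\frac\delta{d-2}$ we have $\gamma_\pp\gtrsim1/\pp$. So Proposition~\ref{prop:obstruction} gives $p(\Lambda)\ge1+\frac\delta{d-2}$.

For the lower bound, take $\Gamma_\pp=\{1\}$ for $\pp\ne3$. Let $\Gamma_3$ consist of the numbers $1+\sum_{i\ge1}x_i3^i$ in which the digit $x_i\in\{0,1,2\}$ is free when $\lfloor i\delta\rfloor>\lfloor(i-1)\delta\rfloor$ and is zero otherwise. Then $n_\Lambda(3^j)$ is comparable to $3^{j\delta}$, while $n_\Lambda(q)\lesssim\log q$ for all other prime powers. So $\delta(\Lambda)=\delta$.

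Let $1+\frac\delta{d-1}<p<2$. The bound \eqref{eq:B} with $g=1$ shows that $a_3<\infty$. The bound \eqref{eq:A} shows that $a_\pp^{p'}\lesssim\pp^{2-d+\epsilon}$ for $\pp\ne3$. Proposition~\ref{prop:euler} and Theorem~\ref{thm:localglobal} now give $p(\Lambda)\le1+\frac\delta{d-1}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:goodbad}]
Only the sharpness remains. For $s=0$, use the last example with $\delta=1$. For $s>0$, choose a set of bad primes over which $\sum\pp^{-s'}$ converges precisely when $s'\ge s$. Take $\Gamma_\pp=\Z_\pp^\times$ at the bad primes and $\Gamma_\pp=\{1\}$ at the others. The hypotheses of the corollary hold by \eqref{eq:count}. At the bad primes $\gamma_\pp\gtrsim\pp^{p'-d}$, so Proposition~\ref{prop:obstruction} applies whenever $p'>d-s$.
\end{proof}

\section{Concluding remarks and open questions}\label{sec:conclusion}

\begin{rem}
In the examples attaining the upper bound of Theorem~\ref{thm:dimension}, each $\Gamma_\pp$ is finite. By \eqref{eq:count}, $\delta_\pp(\Lambda)=0$ for every prime. So \eqref{eq:conj} predicts $p(\Lambda)=1$, whereas $p(\Lambda)$ can be any number in $[1,\frac{d-1}{d-2}]$.
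\end{rem}

\begin{question}
Theorem~\ref{thm:localglobal} says nothing about the critical exponent itself. \emph{Is every admissible lacunary maximal function of restricted weak type at $p=\frac{d-1}{d-2}$?} Theorem~\ref{thm:sharp} rules out weak type, but our test functions are not indicator functions. At $p=1$, the examples in \cite{LLLS} show that $\delta(\Lambda)=0$ does not imply weak type $(1,1)$.
\end{question}

\begin{question}
We have not determined $p(\Lambda)$ for sets of polynomial growth. Proposition~\ref{prop:obstruction} does apply to them. For instance, it gives $p(\Lambda)\ge\frac{d-1}{d-2}$ when $\Lambda$ is the set of $m$th powers of the odd integers, for any $m\ge1$. \emph{If $\Lambda$ is admissible and $\#(\Lambda\cap[1,X])\lesssim X^\gamma$, is $M_\Lambda$ bounded on $\ell^p(\Z^d)$ for $p>\max\{\frac{d-1}{d-2},\,1+\frac{2\gamma}{d-2}\}$?} The case $d=4$, $\gamma=1$ contains the four-dimensional conjecture discussed in \cite{H1}.
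\end{question}

\end{document}
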